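# The operator space UMD property depends on the exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Pisier's operator space UMD property $\mathrm{OUMD}_p$ depends on $p$. The exponents for which an operator space has the property form an open interval, and every interval $(p_0,p_1)$ with $1<p_0<p_1<\infty$ occurs. In particular, for any two distinct $p,q\in(1,\infty)$ there is an operator space $E$ such that $S_p[E]$ is a UMD Banach space and $S_q[E]$ is not.

## 1. Introduction

Pisier's vector-valued Schatten classes $S_p[E]$ [P1] carry the probabilistic theory of Banach spaces over to operator spaces. A basic question is whether the resulting properties depend on $p\in(1,\infty)$. Junge and Parcet [JP] characterized operator space K-convexity and noted that it does not. We settle the question for the UMD property.

An operator space $E$ is $\mathrm{OUMD}_p$ [P1, Definition 4.8] if the $\pm1$ martingale transforms are uniformly bounded on $L_p(M;E)$, over all filtrations of hyperfinite von Neumann algebras $M$ with a faithful normal tracial state. Put
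$$U(E)=\{p\in(1,\infty): E\text{ is }\mathrm{OUMD}_p\}.$$

**Previous results.** For Banach spaces, the UMD property is independent of $p$. For operator spaces, the following was known.

* Pisier and Xu [PX] proved that $U(\mathbb C)=(1,\infty)$ and that $p\in U(S_p)$.
* Musat [M] proved stability under duality and interpolation. She also proved that $p\in U(S_q)$ when $\frac1{2p}<\frac1q<\frac12+\frac1{2p}$. The full range is stated in [M], but Parcet found a gap in the proof; see [Q].
* Musat and Qiu characterized $\mathrm{OUMD}_p$ in terms of $S_p[E]$ (Lemma 1 below).

Independence of $p$ is recorded as unknown in [M]. Qiu [Q] calls it "one of the main open problems in this direction". To my knowledge it has remained open.

**Theorem.**

(a) *For every operator space $E$, the set $U(E)$ is an open interval, possibly empty.*

(b) *For all $1<p_0<p_1<\infty$ there is a separable operator space $E$ with $U(E)=(p_0,p_1)$.*

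**Corollary.** *Let $p,q\in(1,\infty)$ be distinct. There is an $\mathrm{OUMD}_p$ space $E$ that is not $\mathrm{OUMD}_q$. For any such $E$, the space $\ell_q(E)$ is not $\mathrm{OUMD}_r$ for any $r$.*

The last assertion follows from Lemma 1 and the embedding theorem of Junge and Parcet: the spaces $S_q^n[E]$ embed uniformly in $S_r[\ell_q(E)]$ [JP, Theorem 4.2 and Remark 4.3].

Our examples are not explicit. We do not decide whether intervals of the form $(1,p_1)$ or $(p_0,\infty)$ occur, or whether $S_p[S_q]$ is always UMD.

**Method.** We test operator spaces with a map $\Theta$ that cuts each row of a matrix into $N$ intervals. If $E$ is $\mathrm{OUMD}_q$, then $\Theta$ has norm $O(\sqrt N)$ on $S_q[E]$.

Sections 3 and 4 show that building $\Theta$ from triangular projections and maps that are regular at exponent $p$ costs nearly $\sqrt N$. Section 5 turns this into an $\mathrm{OUMD}_p$ space on which $\Theta$ has norm nearly $\sqrt N$. Section 6 shows that lowering the exponent from $p$ to $q$ gains a further factor $N^{1/2q-1/2p}$. So that space is not $\mathrm{OUMD}_q$.

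The lower bound is inspired by quantum ordered search [HNS]. Ramsey's theorem is used as in the theory of spreading models [BS]; see [FHHH] for a related use in communication complexity. The duality step is in the tradition of Kwapień and Hernandez; see [P2, dlS].

## 2. Preliminaries

Matrices are finite and may be rectangular. We write $\|\cdot\|_u$ for the Schatten norm and $u'$ for the conjugate exponent. If $x=w|x|$ is a polar decomposition, put $x^{[z]}=w|x|^z$, the power being taken on the support.

For a matrix over $E$, let $\|\cdot\|_{\infty,E}$ be its operator space norm. Its norm in $S_p[E]$ is
$$\|x\|_{p,E}=\inf\{\|a\|_{2p}\|z\|_{\infty,E}\|b\|_{2p}:x=azb\}.\tag{1}$$
We use the following facts from [P1].

* This norm does not change when $E$ is enlarged.
* Its dual norm under $\langle x,y\rangle=\sum\langle x_{ij},y_{ij}\rangle$ is $\|\cdot\|_{p',E^*}$.
* $S_p[\,\cdot\,]$ commutes with $\ell_p$-sums.
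* $(S_{p_0}[E_0],S_{p_1}[E_1])_\theta=S_{p_\theta}[(E_0,E_1)_\theta]$, where $1/p_\theta=(1-\theta)/p_0+\theta/p_1$.
* For the operator Hilbert space, $\|x\|_{2,OH}^2=\sum\|x_{ij}\|^2$.

Let $T(x)=(1_{i\le j}x_{ij})$ and $T^\perp=\mathrm{id}-T$. Let $\tau_p(E)$ be the norm of $T$ on $S_p[E]$. For real-valued $f,g$, the Schur multiplier $1_{f(i)\le g(j)}$ has norm at most $\tau_p(E)$, as one sees by permuting rows and columns and inserting zero ones.

By Macaev's theorem, $\tau_p(\mathbb C)<\infty$ for $1<p<\infty$. Also $\tau_p(OH)\le\tau_p(\mathbb C)$, since $OH$ is the interpolation midpoint of the row and column subspaces of $S_p$.

**Lemma 1** (Musat, Qiu; see [Q, §4]). *$E$ is $\mathrm{OUMD}_p$ if and only if $S_p[E]$ is UMD, if and only if $\tau_p(E)<\infty$.*

The first equivalence is quoted in [Q] as unpublished, so we recall why its nontrivial direction holds. Let $d_1,\dots,d_m\in M\otimes E$ be martingale differences for a filtration $(M_j)$. We may assume that $M$ lies in the hyperfinite II$_1$ factor $\mathcal R$.

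Choose finite-dimensional unital subalgebras $A_j\subset M_j$ that nearly contain, in $L_p$, the coefficients of $d_1,\dots,d_j$. Since $(A_j'\cap\mathcal R)'\cap\mathcal R=A_j$, there are independent finitely valued random unitaries $g_j\in A_j'\cap\mathcal R$ such that the mean of $g_jd_{j+1}g_j^*$ is close to $\mathbb E_{A_j}d_{j+1}=0$.

Up to arbitrarily small errors, the variables $\mathrm{Ad}(g_1\cdots g_{j-1})d_j$ are classical martingale differences and equal $\mathrm{Ad}(g_1\cdots g_m)d_j$. They take values in $L_p(\mathcal R;E)$, which is UMD when $S_p[E]$ is. This gives the implication.

We shall use Cotlar's identity in the form
$$\operatorname{tr}\big(T(x)\,k\,T(y)^*\big)=\operatorname{tr}\big(T(x)\,T(k)\,y^*\big)+\operatorname{tr}\big(x\,T^\perp(k)\,T(y)^*\big).\tag{2}$$
To check it, split $\sum_{i\le j,\ i\le l}x_{ij}k_{jl}\bar y_{il}$ according to whether $j\le l$.

### Regular maps

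A *$(u,v)$-map* is a map $R(x)=\sum_ia_ixb_i$ between matrix spaces such that, for all matrices $\alpha,\beta$,
$$\|\operatorname{row}_i(a_i\alpha)\|_{2u}\le\|\alpha\|_{2u},\qquad \|\operatorname{col}_i(\beta b_i)\|_{2v}\le\|\beta\|_{2v}.$$
Equivalently, $y\mapsto\sum a_iya_i^*$ and $y\mapsto\sum b_i^*yb_i$ are contractive on the positive parts of $S_u$ and $S_v$ respectively. Hence the adjoint of a $(u,v)$-map is a $(u',v')$-map. By Hölder's inequality, a $(u,u')$-map is a contraction on $S_2$.

A *$p$-map* is a $(p,p)$-map; compare the regular maps of [P3]. The $p$-maps are closed under composition and direct sums, where $R\oplus R'$ discards off-diagonal blocks. They include left and right multiplication by contractions, and the maps
$$x\mapsto\bigoplus_j\lambda_jx\quad(\|\lambda\|_p\le1),\qquad (x_{jl})\mapsto\sum_j\lambda_jx_{jj}\quad(\|\lambda\|_{p'}\le1).\tag{3}$$
Every linear map between matrix spaces is a multiple of a $p$-map.

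## 3. Circuits and the main estimate

Let $N=2^L\ge2$ and $n\ge N$. Let $\Omega$ be the set of nondecreasing maps $\omega:[n]\to[N]$. Let $X$ be the space of $\Omega\times[n]$ matrices and $Y$ the space of $(\Omega\times[N])\times[n]$ matrices. Define $\Theta:X\to Y$ by
$$(\Theta x)_{(\omega,i),t}=1_{i=\omega(t)}\,x_{\omega t}.$$
For every $E$ and $q$,
$$\|\Theta x\|_{q,E}\le2\sqrt N\,\tau_q(E)\,\|x\|_{q,E}.\tag{4}$$
Indeed, first repeat each row $N$ times, which multiplies the norm by $\sqrt N$. Then apply the multiplier $1_{i\le\omega(t)}$, which has the form $1_{f(\omega,i)\le t}$. Finally subtract row $(\omega,i+1)$ from row $(\omega,i)$ for $i<N$.

Fix $p$. A *$K$-circuit* is a finite composition of $p$-maps and maps $K^{-1}T\oplus\mathrm{id}$. Here $T$ acts on square matrices of any size, and the identity summand may be absent. Circuits are closed under composition and direct sums. By (3), they are also closed under absolutely convex combinations.

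Let $\Delta$ be the compact convex set of probability measures $\mu$ on $\Omega\times[n]$ such that, for each $\omega$, the number $\mu(\{\omega\}\times\omega^{-1}(i))$ does not depend on $i$. For a linear map $A:X\to Y$, put
$$\Lambda_\mu(A)=\sum_{\omega,t}\mu(\omega,t)\,A(e_{\omega t})_{(\omega,\omega(t)),t}.$$
Thus $\Lambda_\mu(\Theta)=1$.

**Proposition 2.** *Let $1<p<\infty$ and $0<s<1/2$. There is $K=K(p,s)$ with the following property. For every $N=2^L$ there are $n$ and $\mu\in\Delta$ such that $|\Lambda_\mu(A)|\le KN^{-s}$ for all $K$-circuits $A:X\to Y$.*

The next three lemmas reduce this to a Hilbert space problem.

**Lemma 3.** *Every $K$-circuit is a finite sum $\sum_{k\ge0}K^{-k}A_k$, where each $A_k$ has the form $R_kTR_{k-1}\cdots TR_0$ with $p$-maps $R_j$.*

*Proof.* Suppose the circuit uses $T$ exactly $m$ times. Define a map $R$ on matrices $x\oplus y$, where $y=y_1\oplus\dots\oplus y_m$, as follows. Run the circuit on $x$, but instead of applying the $j$-th copy of $K^{-1}T$ to a block, exchange that block with $y_j$. Then $R$ is a $p$-map. Write
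$$R(x\oplus y)=(R_{00}x+R_{01}y)\oplus(R_{10}x+R_{11}y).$$
The four components are $p$-maps. The original output is $R_{00}x+R_{01}y$, where $y$ solves $y=K^{-1}T(R_{10}x+R_{11}y)$. The $j$-th block of $R_{11}y$ depends only on $y_1,\dots,y_{j-1}$. So the circuit equals the finite sum
$$R_{00}+\sum_{k\ge1}K^{-k}R_{01}T(R_{11}T)^{k-1}R_{10}.\qquad\square$$

The next lemma combines a special case of Junge's Doob inequality [J] with Rubio de Francia's iteration.

**Lemma 4.** *Let $1<u<\infty$. There is $C_0\ge1$ such that every positive matrix $B$ with $\|B\|_u\le1$ has a positive definite majorant $W$ with $\|W\|_u\le3$ and*
$$\|T(xW^z)W^{-z}\|_2\le C_0\|x\|_2\qquad(|\operatorname{Re}z|\le1/2).\tag{5}$$

*Proof.* Let $P_l$ be the projection onto the coordinates $\ge l$, and put $c=\tau_u(\mathbb C)+1$. Write $B=V+V^*$ with $V$ upper triangular and $\|V\|_u\le c\|B\|_u$. Then
$$P_lBP_l=P_lV+V^*P_l\le P_l\frac{|V^*|}{2c}P_l+2c|V|.$$
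Repeat with $|V^*|/2c$ in place of $B$, and continue. This gives a positive matrix $M(B)$ with $\|M(B)\|_u\le4c^2\|B\|_u$ and $P_lBP_l\le M(B)$ for all $l$.

For small $\varepsilon>0$, put $W=\sum_{j\ge0}(8c^2)^{-j}M^j(B+\varepsilon1)$. Then $W\ge B$, $\|W\|_u\le3$ and $P_lWP_l\le8c^2W$. Hence $\|W^zP_lW^{-z}\|_\infty\le\sqrt8\,c$ on the lines $\operatorname{Re}z=\pm1/2$, and therefore between them. The map in (5) multiplies the $l$-th row of $x$ by this matrix. $\square$

From now on, $C_0$ is the constant for $u=\min(p,p')$.

**Lemma 5.** *Let $A=R_kT\cdots TR_0:X\to Y$ with $p$-maps $R_j$. Then the column $\big(A(e_{\omega t})_{(\omega,i),t}\big)_{i\in[N]}$ equals*
$$\lambda\,Q_kG_kQ_{k-1}\cdots G_1Q_0(1).$$
*Here $\lambda\in(0,3^{k+1}]$ depends only on $k$ and $p$, and:*

* *$Q_j(x)=\sum_ia_{ji}(\omega)\,x\,b_{ji}(t)$ is a $(p,p')$-map;*
* *$G_j(x)=T(xW_j(t)^\kappa)W_j(t)^{-\kappa}$, where $W_j(t)$ satisfies (5) and $\kappa\in(-\frac12,\frac12)$ depends only on $p$.*

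*The matrices $a_{ji}(\omega)$ do not depend on $t$. The matrices $b_{ji}(t)$ and $W_j(t)$ do not depend on $\omega$.*

*Proof.* Absorb the map $1\mapsto e_\omega e_t^*$ into $R_0$, and the final compression into $R_k$. The $R_j$ are then $p$-maps whose left coefficients depend only on $\omega$ and whose right coefficients depend only on $t$.

Suppose $p\le2$. Put $\kappa=1-p/2$ and $W_0=1$. If $b_i$ are the right coefficients of $R_j$, use Lemma 4 to choose
$$W_{j+1}\ge\sum_ib_i^*W_jb_i,\qquad\|W_{j+1}\|_p\le3^{j+1}.$$
The last weight is a scalar, and we take $W_{k+1}=3^{k+1}$.

The map $\beta\mapsto\operatorname{col}_i(\beta W_j^zb_iW_{j+1}^{-z})$ is contractive on $S_{2p}$ when $\operatorname{Re}z=0$, and on $S_\infty$ when $\operatorname{Re}z=1/2$. By Stein interpolation, it is contractive on $S_{2p'}$ at $z=\kappa$. So $Q_j(x)=R_j(xW_j^\kappa)W_{j+1}^{-\kappa}$ is a $(p,p')$-map. The weights cancel in the product, leaving $\lambda=W_{k+1}^\kappa$.

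If $p>2$, apply this construction to the adjoint composition, which consists of $p'$-maps and copies of $T$. Then take adjoints again. This changes $\kappa$ to $-\kappa$. $\square$

## 4. Proof of Proposition 2

The constant $K$ is chosen at the end and depends only on $p$ and $s$. By the minimax theorem, it suffices to find $n$ such that every circuit $A$ satisfies $|\Lambda_\mu(A)|\le KN^{-s}$ for some $\mu\in\Delta$.

Suppose there is no such $n$. Then for every $n\ge N$ there is a circuit $A^{(n)}$ with
$$|\Lambda_\mu(A^{(n)})|>KN^{-s}\qquad\text{for all }\mu\in\Delta.\tag{6}$$
Expand $A^{(n)}=\sum_kK^{-k}A_k^{(n)}$, adding zero summands as needed. Apply Lemma 5 to every $A_k^{(n)}$.

### 4.1. A Ramsey limit

Pad all matrices with zeros, so that they are finitely supported matrices on $\ell_2$. Interpret $\operatorname{row}_i$ and $\operatorname{col}_i$ through a fixed bijection $\mathbb N^2\to\mathbb N$. Let $\mathbb F=\mathbb Q(p,\sqrt{-1})$.

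Consider families $F=(F^{(n)})_n$ of matrix-valued functions on $[n]^d$, with $d$ independent of $n$. Fix a countable collection of such families, called *terms*. We require it to contain the constant $e_{11}$ and all the weights $W_j(t)$ from Lemma 5, for all $k$. We also require closure under:

* adding, permuting and identifying variables;
* $\mathbb F$-linear combinations, products, adjoints and finite columns;
* $F\mapsto T(F)$, and $F\mapsto F^{[z]}$ for $z\in\mathbb F$;
* $F\mapsto\operatorname{col}_i(F\,b_{ji}(t))$, for each $j$ and $k$.

A term *has exponent $u$* if its values are bounded in $S_u$, uniformly in $n$ and in the variables. Exponents of terms are always taken in $\mathbb F\cap(1,\infty)$. A term is *bounded* if its values are uniformly bounded in operator norm.

By the finite Ramsey theorem, we can choose integers $n_\nu$ and sets $H_\nu\subset[n_\nu]$ of size $3\cdot2^\nu$ with the following property:

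> Whenever a term $F$ has exponent $u$, the oscillation of $\|F\|_u$ over increasing tuples from $H_\nu$ tends to zero as $\nu\to\infty$.

The same then holds for tuples of any fixed order type. All limits in $\nu$ below are taken along a fixed free ultrafilter, and we suppress $\nu$ from the notation. Such limits of locally uniformly bounded holomorphic functions are holomorphic.

**Lemma 6.** *Let the term $F(t,\bar t)$ have exponent $u$, and let $\varepsilon>0$. There is $m$ such that, for almost all $\nu$,*
$$\Big\|\operatorname*{avg}_{t\in J}F(t,\bar t)-\operatorname*{avg}_{t\in J'}F(t,\bar t)\Big\|_u\le\varepsilon.$$
*This holds for all subsets $J<J'$ of $H_\nu$ with at least $m$ elements each, and all tuples $\bar t$ from $H_\nu$ with no entry in $[\min J,\max J']$.*

*Proof.* There are finitely many order types of $(t,\bar t)$, so fix one. For each large $\nu$, choose $\bar t$ and $t_1<\dots<t_\nu$ such that every $(t_i,\bar t)$ has that type.

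The elements $F(t_i,\bar t)$ form a bounded sequence in the ultrapower of $S_u$, which is uniformly convex. By the Banach–Saks property, a subsequence has convergent Cesàro means. So for some $m$, the averages of its first $m$ terms and of its next $m$ terms differ by less than $\varepsilon/2$.

By the Ramsey property, the assertion follows whenever $|J|=|J'|=m$. For larger sets, average over their $m$-element subsets. $\square$

Call the middle third of $H_\nu$ the *window*. Identify it, in order, with $2^{-\nu}\mathbb Z\cap[0,1)$, and write $\mathbb E_t$ for the average over it. A *step function* is a dyadic step function on $[0,1)$ that does not depend on $\nu$.

If a step function $\varphi$ has mean zero and is supported in an interval $I$, Lemma 6 gives
$$\|\mathbb E_t\,\varphi(t)F(t,\bar t)\|_u\to0,\quad\text{uniformly over tuples $\bar t$ with no entry in $I$.}\tag{7}$$

An *outer parameter* is the $i$-th smallest or the $i$-th largest point of $H_\nu$, with $i$ independent of $\nu$. A *profile* is a term in which one variable ranges over the window and the others are replaced by outer parameters. A *kernel* is defined in the same way, with two variables in the window.

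Choose $\omega=\omega_\nu\in\Omega$ equal to $i$ on the part $[(i-1)/N,i/N)$ of the window. Let $\mu\in\Delta$ be the uniform measure on $\{\omega\}\times\text{window}$. From now on we use only this $\omega$.

### 4.2. The limit Hilbert space

Identify a family $(\xi_t)$ of matrices indexed by the window with the block row $\xi=2^{-\nu/2}(\xi_t)_t$. Thus
$$\xi\eta^*=\mathbb E_t\,\xi_t\eta_t^*,\qquad\|\xi\|_u\le\max_t\|\xi_t\|_u\quad(u\ge2).$$
The map $T$ acts on each block. It is uniformly bounded on such rows in every $S_u$, $1<u<\infty$.

Let $\mathcal K$ be the Hilbert space ultraproduct of these rows under the $S_2$ norm. The maps $Q_j$ and $G_j$ act on $\mathcal K$ blockwise. They commute with multiplication by step functions.

Let $b\in\mathbb F\cap(2,\infty)$ and $1/a+1/b=1/2$. Let $\mathcal H_b\subset\mathcal K$ be the closure of the set of rows
$$\alpha\beta=(\alpha\beta_t)_t.$$
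Here $\beta$ is a profile of exponent $b$, and $\alpha$ is an **arbitrary** sequence of matrices that is bounded in $S_a$ and independent of $t$. Stacking rows and columns shows that this set is linear.

**Lemma 7.** *The space $\mathcal H=\mathcal H_b$ does not depend on $b$. Let $\mathcal L$ be the closed span of the vectors $\varphi\xi$, where $\varphi$ is a step function and $\xi\in\mathcal H$. Then $\varphi\xi\mapsto\varphi\otimes\xi$ identifies $\mathcal L$ isometrically with $L_2([0,1];\mathcal H)$. Each $Q_j$ acts on this space as a constant contraction of $\mathcal H$.*

*Proof.* The $\mathcal K$-valued function
$$z\mapsto\big(\alpha^{[a(1/2-z)]}\beta_t^{[bz]}\big)_t$$
is holomorphic on $0<\operatorname{Re}z<1/2$. For any other admissible exponent $\tilde b$, its values on $1/\tilde b+\sqrt{-1}\,\mathbb Q$ lie in $\mathcal H_{\tilde b}$. Hence all its values do. Taking $z=1/b$ gives $\mathcal H_b\subset\mathcal H_{\tilde b}$.

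Apply (7) to $\beta_t\tilde\beta_t^{\,*}$. This gives $\langle\varphi\xi,\tilde\xi\rangle=(\int\varphi)\langle\xi,\tilde\xi\rangle$ for $\xi=\alpha\beta$ and $\tilde\xi=\tilde\alpha\tilde\beta$, which proves the identification.

Finally, take $b=2p'$. Then
$$Q_j(\alpha\beta)_t=\operatorname{row}_i(a_{ji}(\omega)\alpha)\operatorname{col}_i(\beta_tb_{ji}(t)),$$
so $Q_j\mathcal H\subset\mathcal H$. $\square$

Let $\Pi$ be the orthogonal projection of $\mathcal K$ onto $\mathcal H$. On $\mathcal L$ it is integration over $[0,1]$. Note that blockwise right multiplication by a bounded profile preserves $\mathcal H$.

We need one more observation. Let $x$ and $y$ be bounded sequences in $S_u$ and $S_v$, where $u,v\ge2$, and let $0<z<1$. Then
$$\|xy^*\|_{(1/u+1/v)^{-1}}\to0\quad\Longrightarrow\quad\|x^{[z]}y^*\|_{(z/u+1/v)^{-1}}\to0.\tag{8}$$
This is the three lines theorem, applied between $\operatorname{Re}z=0$ and $\operatorname{Re}z=1$.

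In the next two proofs, powers and moduli of a row refer to the **whole row matrix**.

**Lemma 8.** $T\mathcal L\subset\mathcal L$.

*Proof.* Let $\zeta\in\mathcal K$ be orthogonal to $\mathcal L$. Let $\beta$ be a profile of exponent $8$, and let $\alpha$ be bounded in $S_{8/3}$. It suffices to show that $\zeta\perp T(\alpha\beta)$.

Let $\gamma$ be a profile of exponent $4$ and $\varphi$ a step function. Left factors in the definition of $\mathcal H$ are arbitrary, so $\zeta\perp\mathcal L$ gives $\|(\varphi\gamma)\zeta^*\|_{4/3}\to0$. Put $y=\zeta^{[1/4]}$, which is bounded in $S_8$. By (8),
$$\|(\varphi\gamma)y^*\|_{8/3}\to0.\tag{9}$$

*Step 1.* Let $F$ be a kernel of exponent $4$, and let $\mathbf F=2^{-\nu}(F(t',t))_{t',t}$ be the corresponding block matrix. We claim that
$$\|\mathbf Fy^*\|_{8/3}\to0.\tag{10}$$

Divide the window into dyadic intervals of length $h$, and write $\mathbf F=\sum\mathbf F_{I'I}$ accordingly. The $S_4$ norm of a block matrix is at most the $\ell_2$-sum of the $S_4$ norms of its blocks. Hence
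$$\Big\|\sum_I\mathbf F_{II}\Big\|_4\le C\sqrt h.$$

Now let $I'<I$ and $\varepsilon>0$. Apply Lemma 6, in the variable $t'$, to $F(t',t_1)^*F(t',t_2)$ with $t_1,t_2\in I$. Take $J'=I'$. Take for $J$ a set of left outer parameters $c_1,\dots,c_m$ that lie to the right of all left parameters used in $F$.

Let $\gamma_j$ be the row $(1_I(t)F(c_j,t))_t$. Summing the squared errors over $t_1,t_2$ gives
$$\Big\|\mathbf F_{I'I}^*\mathbf F_{I'I}-\frac hm\sum_{j=1}^m\gamma_j^*\gamma_j\Big\|_2\le\varepsilon.$$
Each $F(c_j,\cdot)$ is a profile of exponent $4$. So (9) yields
$$\lim\|\mathbf F_{I'I}y^*\|_{8/3}^2=\lim\|y\mathbf F_{I'I}^*\mathbf F_{I'I}y^*\|_{4/3}\le\varepsilon\lim\|y\|_8^2.$$
For $I'>I$, use right outer parameters instead. Letting $\varepsilon\to0$ and then $h\to0$ proves (10).

*Step 2.* Let $\operatorname{Re}z=3/4$ and $\zeta_z=\zeta^{[z]}$. Then $\zeta_z=|\zeta^*|^{z-1/4}y$ is bounded in $S_{8/3}$. By (10) and Hölder's inequality, $\|\mathbf F\zeta_z^*\|_{8/5}\to0$ for every kernel $F$ of exponent $4$.

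Apply this to
$$F_1(t',t)=T(\beta_{t'}^*\beta_t),\qquad F_2(t',t)=T^\perp(\beta_t^*\beta_{t'})^*.$$
By (2),
$$\|T(\zeta_z)\beta^*\|_2^2=\operatorname{tr}\big(T(\zeta_z)\mathbf F_1\zeta_z^*\big)+\operatorname{tr}\big(\zeta_z\mathbf F_2^*T(\zeta_z)^*\big)\to0.$$

Now consider
$$g(z)=\lim\operatorname{tr}\Big(T(\zeta^{[z]})\,\beta^*\,(\alpha^*)^{[(7-4z)/3]}\Big).$$
The reciprocal exponents of the three factors are $\operatorname{Re}z/2$, $1/8$ and $7/8-\operatorname{Re}z/2$. They sum to $1$, so $g$ is holomorphic on $0<\operatorname{Re}z<7/4$. We have shown that $g$ vanishes on the line $\operatorname{Re}z=3/4$. Therefore $\langle\zeta,T(\alpha\beta)\rangle=g(1)=0$. $\square$

**Lemma 9.** *Let $\xi,\tilde\xi\in\mathcal H$, and let $v,\tilde v$ be bounded profiles. Let $\varphi,\psi$ be mean-zero step functions supported in disjoint intervals. Put*
$$\eta_t=\varphi(t)T(\xi_t)v_t,\qquad\tilde\eta_t=\psi(t)T(\tilde\xi_t)\tilde v_t.$$
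*Then $\Pi\eta\perp\Pi\tilde\eta$.*

*Proof.* We may assume that $\xi=\alpha\beta$ and $\tilde\xi=\tilde\alpha\tilde\beta$, with profiles of exponent $8$. For $-1<\operatorname{Re}z<3$, put
$$\alpha_z=\alpha^{[1-z/3]},\qquad\eta(z)_t=\varphi(t)T(\alpha_z\beta_t)v_t.$$
The row $\eta(z)$ is bounded in the Schatten class of reciprocal exponent $1/2-\operatorname{Re}z/8$, locally uniformly in $z$.

Given $\varepsilon>0$, choose $\sigma\gamma\in\mathcal H$ within $\varepsilon$ of $\Pi\tilde\eta$. Here $\sigma$ is bounded in $S_{8/3}$, and $\gamma$ is a profile with $\|\gamma_t\|_8\le1$.

*Step 1.* We claim that
$$\lim\operatorname{tr}\big(\eta(z)|\gamma|^z\tilde\eta^*\big)=0\qquad(0<\operatorname{Re}z<3).\tag{11}$$
By holomorphy, it suffices to treat rational $z\in(2,3)$. For such $z$,
$$|\gamma|^z=\gamma^*\Gamma^c\gamma,\qquad c=z/2-1\in(0,\tfrac12),\qquad\Gamma=\mathbb E_t\gamma_t\gamma_t^*.$$

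By Lemma 6, $\Gamma$ is approximated arbitrarily well in $S_4$ by the average $\Gamma_m$ of $\gamma_t\gamma_t^*$ over $m$ new outer parameters. The Birman–Koplienko–Solomyak inequality [BKS] gives
$$\|\Gamma^c-\Gamma_m^c\|_{4/c}\le\|\Gamma-\Gamma_m\|_4^c.$$
So we may replace $\Gamma$ by $\Gamma_m$.

Then $k(t,t')=v_t\gamma_t^*\Gamma_m^c\gamma_{t'}\tilde v_{t'}^*$ is a kernel of exponent $8/z$. By (2), the trace in (11) becomes the average over $t,t'$ of $\varphi(t)\overline{\psi(t')}$ times
$$\operatorname{tr}\Big(T(\alpha_z\beta_t)\,\big[T(k(t,t'))\tilde\beta_{t'}^*\big]\,\tilde\alpha^*\Big)+\operatorname{tr}\Big(\alpha_z\,\big[\beta_tT^\perp(k(t,t'))\big]\,T(\tilde\alpha\tilde\beta_{t'})^*\Big).$$
Both brackets are kernels of exponent $8/(z+1)$.

In the first summand, fix $t$ in the support of $\varphi$ and average over $t'$. Only the bracket depends on $t'$, and $t$ lies outside the interval supporting $\psi$. So this average tends to zero, uniformly in $t$, by (7) and Hölder's inequality. In the second summand, fix $t'$ and average over $t$ in the same way. This proves (11).

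*Step 2.* Since $\tilde\eta-\Pi\tilde\eta\perp\mathcal H$, we have $\|\gamma(\tilde\eta-\Pi\tilde\eta)^*\|_{8/5}\to0$. By (8), for $0<z<1$ we may replace $\tilde\eta$ by $\Pi\tilde\eta$ in (11). Hence
$$\Big|\lim\operatorname{tr}\big(\eta(z)\,(\gamma^*)^{[1+z]}\sigma^*\big)\Big|=\Big|\lim\operatorname{tr}\big(\eta(z)|\gamma|^z(\sigma\gamma)^*\big)\Big|\le C\varepsilon\qquad(0<z<1).$$
The constant $C$ does not depend on $z$ or $\varepsilon$, because $\|\gamma\|_8\le1$.

The limit on the left is holomorphic on $-1<\operatorname{Re}z<3$. Letting $z\to0$ gives $|\langle\eta,\sigma\gamma\rangle|\le C\varepsilon$. Since $\varepsilon$ is arbitrary, $\langle\eta,\Pi\tilde\eta\rangle=0$. $\square$

### 4.3. Smoothness is preserved

On $\mathcal L=L_2([0,1];\mathcal H)$, let $\mathsf E_j$ be the conditional expectation onto dyadic intervals of length $2^{-j}$. Put $\mathsf d_0=\mathsf E_0$ and $\mathsf d_j=\mathsf E_j-\mathsf E_{j-1}$. Define
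$$|f|_s=\sum_{j\ge0}2^{js}\|\mathsf d_jf\|.$$

**Lemma 10.** *Each map $G=G_j$ from Lemma 5 preserves $\mathcal L$. Moreover $|Gf|_s\le C_1|f|_s$, with a constant $C_1\ge C_0$ depending only on $p$ and $s$.*

*Proof.* Let $W_t$ be the weight defining $G$, and put
$$G^z(\xi)_t=T(\xi_tW_t^z)W_t^{-z}.$$
By (5), this is a holomorphic family of operators on $\mathcal K$ for $|\operatorname{Re}z|<1/2$, of norm at most $C_0$.

For $z\in\sqrt{-1}\,\mathbb Q$, the families $W_t^{\pm z}$ are bounded profiles. So for $z,w\in\sqrt{-1}\,\mathbb Q$, Lemmas 8 and 9 give
$$G^z\mathcal L\subset\mathcal L,\qquad\Pi(\varphi G^z\xi)\perp\Pi(\psi G^w\xi),$$
with $\xi,\varphi,\psi$ as in Lemma 9. By analytic continuation in each variable, both statements hold at $z=w=\kappa$.

Fix $\xi\in\mathcal H$ and let $g=G\xi\in L_2([0,1];\mathcal H)$. Since $G$ commutes with step functions, $\|g(t)\|\le C_0\|\xi\|$ almost everywhere. Also $\int\varphi g\perp\int\psi g$.

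Take for $\varphi$ and $\psi$ differences of normalized indicators of small dyadic intervals. At Lebesgue points $t_1<t_2<t_3<t_4$ we obtain
$$g(t_2)-g(t_1)\perp g(t_4)-g(t_3).$$
Approximate continuity extends this to $t_2=t_3$. Thus $g$ has orthogonal increments on its Lebesgue set. For any increasing sequence of Lebesgue points,
$$\sum_i\|g(t_{i+1})-g(t_i)\|^2\le4C_0^2\|\xi\|^2.$$
Summing squared oscillations over dyadic intervals gives
$$\|g-\mathsf E_lg\|^2\le4C_0^2\,2^{-l}\|\xi\|^2.$$

Now suppose $f=\mathsf E_jf$, and apply the last estimate to each of the $2^j$ values of $f$. This gives
$$\|\mathsf d_lGf\|\le2C_0\,2^{(j-l+1)/2}\|f\|\qquad(l>j).$$
For $l\le j$ we have $\|\mathsf d_lGf\|\le C_0\|f\|$. Since $0<s<1/2$, summation gives $|Gf|_s\le C_12^{js}\|f\|$. For general $f$, apply this to each $\mathsf d_jf$ and sum. $\square$

### 4.4. Conclusion

The constant $e_{11}$ lies in $\mathcal H$ and has $|e_{11}|_s=1$. By Lemmas 5, 7 and 10, the output of $A_k^{(n_\nu)}$ defines $f_k\in\mathcal L$ with $|f_k|_s\le3^{k+1}C_1^k$.

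Let $e(t)=e_{\omega(t),1}$. This function takes $N$ orthonormal values in $\mathcal H$ on the $N$ dyadic intervals of length $2^{-L}$. Hence $\|\mathsf d_je\|\le2^{(j-L)/2}$ for $j\le L$, and $\mathsf d_je=0$ for $j>L$. It follows that
$$\big|\lim\Lambda_\mu(A_k^{(n_\nu)})\big|=|\langle f_k,e\rangle|\le N^{-s}|f_k|_s\le3^{k+1}C_1^kN^{-s}.$$

Take $K=7C_1$. Before passing to the limit we have $|\Lambda_\mu(A_k^{(n_\nu)})|\le3^{k+1}C_0^k$, so the series in $k$ converges uniformly in $\nu$. Therefore
$$\lim|\Lambda_\mu(A^{(n_\nu)})|\le N^{-s}\sum_{k\ge0}3(3/7)^k<6N^{-s}.$$
This contradicts (6) and proves Proposition 2. $\square$

## 5. From circuits to operator spaces

We first characterize the norms of $S_p[E]$, in the spirit of Ruan's theorem.

**Lemma 11.** *Let $V$ be a finite-dimensional vector space. Suppose that the matrices over $V$ of all sizes carry norms such that*
$$\|Rf\|\le\|f\|\ \text{ for all $p$-maps }R,\qquad\|f\oplus g\|^p=\|f\|^p+\|g\|^p.$$
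*Then $\|\cdot\|=\|\cdot\|_{p,E}$ for an operator space structure $E$ on $V$.*

*Proof.* Put
$$\mathcal N(z)=\sup\{\|azb\|:\|a\|_{2p},\|b\|_{2p}\le1\},\qquad\Phi_z(\rho,\sigma)=\|\rho^{1/2p}z\sigma^{1/2p}\|^p\quad(\rho,\sigma\ge0).$$
By polar decomposition, $\mathcal N(z)^p$ is the maximum of $\Phi_z$ over the set $D$ of pairs of density matrices.

*The function $\Phi_z$ is concave.* Let $\rho=\rho_1+\rho_2$ and $\sigma=\sigma_1+\sigma_2$, with all summands positive definite. The map $\alpha\mapsto\bigoplus_i\rho_i^w\rho^{-w}\alpha$ is contractive on $S_\infty$ for $\operatorname{Re}w=0$ and on $S_2$ for $\operatorname{Re}w=1/2$. So it is contractive on $S_{2p}$ for $w=1/2p$. Hence
$$f\mapsto\bigoplus_{i=1}^2\rho_i^{1/2p}\rho^{-1/2p}f\,\sigma^{-1/2p}\sigma_i^{1/2p}$$
is a $p$-map. This shows that $\Phi_z$ is superadditive. It is also homogeneous of degree one, so it is concave.

*Factorization.* Fix $f$, a positive definite pair $d_0\in D$, and $0<\varepsilon<1$. Put $D_\varepsilon=(1-\varepsilon)D+\varepsilon d_0$. To each $(\rho,\sigma)\in D_\varepsilon$, assign the set of maximizers of $\Phi_z$ on $D_\varepsilon$, where $z=\rho^{-1/2p}f\sigma^{-1/2p}$.

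This correspondence has closed graph and nonempty convex values. By Kakutani's theorem it has a fixed point. At that point, concavity gives
$$(1-\varepsilon)\mathcal N(z)^p\le\max_{D_\varepsilon}\Phi_z=\|f\|^p.$$
Thus
$$f=azb,\qquad\|a\|_{2p}=\|b\|_{2p}=1,\qquad\mathcal N(z)\le(1-\varepsilon)^{-1/p}\|f\|.\tag{12}$$

The dual norms $\|\cdot\|_*$ on matrices over $V^*$ satisfy the same hypotheses with $p'$ in place of $p$. Let $\mathcal N_*$ be the corresponding supremum. Define an operator space structure on $V$ by
$$\|z\|_{\infty,E}=\sup_{\mathcal N_*(w)\le1}\big\|\big(\langle z_{ij},w_{kl}\rangle\big)_{(i,k),(j,l)}\big\|_\infty.$$
Then $\|w\|_{\infty,E^*}\le\mathcal N_*(w)$.

The number $\langle azb,cwd\rangle$ is the bilinear form of the displayed matrix, evaluated at the Hilbert–Schmidt vectors $a^{\mathsf t}c$ and $bd^{\mathsf t}$. Every unit vector of $S_2$ is a product of unit vectors of $S_{2p}$ and $S_{2p'}$. Hence $\|z\|_{\infty,E}\le\mathcal N(z)$.

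Now (1), (12) and the dual version of (12) give $\|\cdot\|_{p,E}\le\|\cdot\|$ and $\|\cdot\|_{p',E^*}\le\|\cdot\|_*$. By duality, equality holds. $\square$

**Proposition 12.** *Let $\Lambda$ be a linear functional on the maps $X\to Y$, with $|\Lambda|\le1$ on $K$-circuits. Then there are a finite-dimensional operator space $E$ and elements $x\in X\otimes E$, $y\in Y\otimes E^*$ such that*
$$\tau_p(E)\le K,\qquad\|x\|_{p,E}\le1,\qquad\|y\|_{p',E^*}\le1,\qquad\langle Ax,y\rangle=\Lambda(A)\ \text{ for all }A.$$

*Proof.* Let $V=X^*$. A matrix over $V$ is a linear map $f$ from $X$ to a matrix space. Let $\iota$ be the identity of $X$. Write $f\succeq g$ if $g=A\circ f$ for some $K$-circuit $A$. This preorder is compatible with direct sums. Put
$$\psi(f)=\inf\{\lambda^p:\lambda\ge0,\ \lambda\iota\succeq f\},\qquad\chi(f)=\sup\{|\Lambda(g)|^p:f\succeq g,\ g:X\to Y\}.$$
By (3), $\psi$ is subadditive and $\chi$ is superadditive under $\oplus$. Also $\chi$ is monotone, and $0\le\chi\le\psi<\infty$.

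We claim that there is a function $\phi$ with $\chi\le\phi\le\psi$ and
$$\sum_i\phi(f_i)\ge\sum_j\phi(g_j)\qquad\text{whenever }\bigoplus_if_i\succeq\bigoplus_jg_j.\tag{13}$$
By compactness, it suffices to satisfy finitely many of these inequalities.

Suppose that this is impossible. By separation, some combination of them with nonnegative rational coefficients, and hence one with integer coefficients, fails throughout the box $\chi\le\phi\le\psi$. Cancel the terms common to its two sides. We obtain disjoint finite multisets $\mathcal A,\mathcal B$ and a possibly empty matrix $w$ with
$$\Big(\bigoplus\mathcal A\Big)\oplus w\succeq\Big(\bigoplus\mathcal B\Big)\oplus w,\qquad\sum_{\mathcal A}\psi<\sum_{\mathcal B}\chi.$$
By reusing the single copy of $w$, we can convert $m$ copies of $\mathcal A$ into $m$ copies of $\mathcal B$. Therefore
$$m\sum_{\mathcal B}\chi\le m\sum_{\mathcal A}\psi+\psi(w)$$
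for every $m$, a contradiction. This proves the claim. (It is a sandwich argument for semigroups, as in [F]; the reuse of $w$ also parallels the catalysts of [BY].)

By (13), $\phi$ is additive and monotone. By (3), the sum of $m$ copies of $f$ is equivalent under $\succeq$ to $m^{1/p}f$. Together with monotonicity, this gives $\phi(\lambda f)=|\lambda|^p\phi(f)$. Again by (3),
$$\phi(f+g)\le\theta^{1-p}\phi(f)+(1-\theta)^{1-p}\phi(g)\qquad(0<\theta<1).$$
Optimizing in $\theta$ shows that $\phi^{1/p}$ is a seminorm.

Extracting or inserting one entry is a $p$-map, so a matrix is null exactly when all its entries are null. Factor out the null vectors of $V$ and apply Lemma 11 to obtain $E$.

Since $f\succeq K^{-1}Tf$, we have $\tau_p(E)\le K$. Take $x=\iota$, and let $y$ be the functional $\Lambda$. The norm bounds follow from $\phi(\iota)\le\psi(\iota)\le1$ and $|\Lambda|^p\le\chi\le\phi$. $\square$

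## 6. Changing the exponent

**Proposition 13.** *Let $1<q<p<\infty$, $0<s<1/2$ and $\delta=\frac1{2q}-\frac1{2p}$. There are constants $K,C$ with the following property. For each $N=2^L\ge2$ there are $n$, a finite-dimensional operator space $E_N$, and elements $x\in X\otimes E_N$, $y\in Y\otimes E_N^*$ such that*
$$\tau_p(E_N)\le K,\qquad\|x\|_{q,E_N}\le2,\qquad\|y\|_{q',E_N^*}\le CN^{-s-\delta},\qquad\langle\Theta x,y\rangle=\tfrac12.$$
*Moreover, the vector space $E_N$ carries an $OH$ structure $F_N$ with $\|x\|_{2,F_N}\le2$ and $\|y\|_{2,F_N^*}\le1$.*

*Proof.* Propositions 2 and 12 give $\mu\in\Delta$, a space $E$ with $\tau_p(E)\le K$, and matrices $x',y'$ such that $\|x'\|_{p,E}\le1$, $\|y'\|_{p',E^*}\le KN^{-s}$ and
$$\langle x'_{\omega t},y'_{(\tilde\omega,i),\tilde t}\rangle=1_{\omega=\tilde\omega}\,1_{t=\tilde t}\,1_{i=\omega(t)}\,\mu(\omega,t).\tag{14}$$

*Diagonal weights.* Let $\mathbb G=\{\pm1\}^\Omega\times\{\pm1\}^n$, with uniform measure. Replace $E$ by $L_p(\mathbb G;E)$. Multiply both $x'_{\omega t}$ and $y'_{(\omega,i),t}$ by the character $\epsilon_\omega\epsilon_t$. By Fubini's theorem, all the properties above persist.

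Consider the positive definite pairs $(A,B)$ with $\|A^{-1/2}x'B^{-1/2}\|_{\infty,E}\le1$. They form a convex set, because in a concrete representation of $E$ the condition reads
$$\begin{pmatrix}A\otimes1&x'\\x'^*&B\otimes1\end{pmatrix}\ge0.$$
Translations of $\mathbb G$ are complete isometries of $E$. So this set is invariant under conjugation by diagonal sign matrices.

By averaging, the weights for $x'$ in (1) may therefore be taken diagonal. The same argument applies to $y'$, whose left weight becomes block diagonal. We obtain
$$x'=a\,x_0\,b,\qquad y'=c\,y_0\,d,\qquad\|x_0\|_{\infty,E}\le2,\qquad\|y_0\|_{\infty,E^*}\le2KN^{-s}.$$
Here $a,b,d$ are diagonal, and $c=\bigoplus_\omega c_\omega$ has $N\times N$ blocks. All four are positive definite, and
$$\|a\|_{2p}=\|b\|_{2p}=\|c\|_{2p'}=\|d\|_{2p'}=1.$$

*Flattening.* Let $\pi_\omega$ be the projection onto $N/2$ eigenvectors of $c_\omega$ with the smallest eigenvalues. These eigenvalues are at most $(N/2)^{-1/2p'}\|c_\omega\|_{2p'}$. Hence
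$$\|\pi_\omega c_\omega\|_{2q'}\le(N/2)^{-\delta}\|c_\omega\|_{2p'}.$$

Put $r_\omega=a_\omega\|c_\omega\|_{2p'}$ and $h_t=b_td_t$. By Hölder's inequality, $\sum r_\omega^2\le1$ and $\sum h_t^2\le1$. Define
$$x=\operatorname{diag}(r_\omega^{1/q})\,x_0\,\operatorname{diag}(h_t^{1/q}),\qquad y=\Big(\bigoplus_\omega a_\omega r_\omega^{-1/q}\pi_\omega c_\omega\Big)\,y_0\,\operatorname{diag}(h_t^{1/q'}).$$
By (1),
$$\|x\|_{q,E}\le2,\qquad\|y\|_{q',E^*}\le2KN^{-s}(N/2)^{-\delta}.$$

The entries of $x$ and $y$ satisfy (14) with $1_{i=\omega(t)}$ replaced by $(\pi_\omega)_{i,\omega(t)}$. Since $\mu\in\Delta$,
$$\langle\Theta x,y\rangle=\sum_{\omega,t}\mu(\omega,t)(\pi_\omega)_{\omega(t),\omega(t)}=\sum_\omega\mu(\{\omega\}\times[n])\frac{\operatorname{tr}\pi_\omega}N=\frac12.$$

Let $E_N$ be the span of the entries of $x$, and restrict the entries of $y$ to it. The nonzero $x_{\omega t}$ belong to distinct characters of $\mathbb G$, so they form a basis of $E_N$.

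Declare them orthogonal with squared norms $\mu(\omega,t)+(n|\Omega|)^{-1}$, and let $F_N$ be the associated $OH$ structure. Then $\|x\|_{2,F_N}^2\le2$ and $\|y\|_{2,F_N^*}^2\le\sum\mu(\omega,t)=1$. $\square$

This already disproves independence of $p$. Choose $s<1/2$ with $s+\delta>1/2$. By (4),
$$\tau_q(E_N)\ge\frac{N^{s+\delta-1/2}}{8C}\longrightarrow\infty.$$
So the $\ell_p$-sum of the spaces $E_N$ is $\mathrm{OUMD}_p$ and is not $\mathrm{OUMD}_q$.

## 7. Proof of the Theorem

**Part (a).** By Lemma 1 and interpolation, $U(E)$ is an interval. We show that it is open.

Let $\mathcal T_u^+$ and $\mathcal T_u^-$ be the closures in $S_u[E]$ of the finite upper triangular matrices and of the finite strictly lower triangular matrices. Fix $1<u_0<u_1<\infty$. We claim that
$$(\mathcal T_{u_0}^\pm,\mathcal T_{u_1}^\pm)_\theta=\mathcal T_{u_\theta}^\pm$$
with equivalent norms. One inclusion is immediate.

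For the other, let $x$ be upper triangular. Take a nearly optimal factorization $x=azb$ in (1) at exponent $u_\theta$, with $a,b$ invertible and of norm one. By QR factorization, we may absorb unitaries into $z$ and take $a,b$ upper triangular. Then $z$ is upper triangular too.

Put $\lambda(w)=u_\theta((1-w)/u_0+w/u_1)$. The function
$$w\mapsto T(a^{[\lambda(w)]})\,z\,T(b^{[\lambda(w)]})$$
has upper triangular values and equals $x$ at $w=\theta$. Its boundary norms are at most a constant times $\|z\|_{\infty,E}$, since $T$ is bounded on the scalar classes $S_{2u_0}$ and $S_{2u_1}$. The lower triangular case is the same, with lower triangular $a$ and $b$. This proves the claim.

The addition map $\mathcal T_u^+\oplus\mathcal T_u^-\to S_u[E]$ is invertible exactly when $\tau_u(E)<\infty$. By Shneiberg's theorem [S], the parameters $\theta\in(0,1)$ at which an operator between complex interpolation scales is invertible form an open set. Hence $U(E)$ is open.

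**Part (b).** Write $J(E)=\{1/u:u\in U(E)\}$, and put $l=1/p_1$ and $h=1/p_0$. We first construct a space $Z$ with
$$J(Z)=(l',h)\qquad\text{for some }l'<l.\tag{15}$$

Choose $1/p<1/q<l$, and then $s<1/2$ with $s+\delta>1/2$. With the spaces of Proposition 13, put
$$E=\Big(\bigoplus_NE_N\Big)_{\ell_p},\qquad F=\Big(\bigoplus_NF_N\Big)_{\ell_2}=OH,\qquad Z_\theta=(E,F)_\theta.$$
Since $1/p\in J(E)$ and $J(F)=(0,1)$, interpolation gives
$$J(Z_\theta)\supset\Big(\frac{1-\theta}p,\ \frac{1-\theta}p+\theta\Big).\tag{16}$$

By reiteration, the set $\{(\theta,v):0<\theta<1,\ v\in J(Z_\theta)\}$ is convex. So $H(\theta)=\sup J(Z_\theta)$ is concave, and hence continuous, on $(0,1)$. By (16), $H(\theta)\to1$ as $\theta\to1$.

Put $1/q_\theta=(1-\theta)/q+\theta/2$. The space $(E_N,F_N)_\theta$ embeds completely isometrically in $Z_\theta$. Interpolating the bounds of Proposition 13 and using (4), we get
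$$\tfrac12\le4\sqrt N\,\tau_{q_\theta}(Z_\theta)\,(CN^{-s-\delta})^{1-\theta}\qquad\text{for all }N=2^L.$$

For small $\theta$ we have $(1-\theta)(s+\delta)>1/2$, so $1/q_\theta\notin J(Z_\theta)$. The point $1/q_\theta$ lies above the midpoint of the interval in (16). Therefore $H(\theta)\le1/q_\theta<h$ for small $\theta$.

By continuity, $H(\theta)=h$ for some $\theta$. By part (a) and (16), the space $Z=Z_\theta$ satisfies (15).

Now apply the same construction to the interval $(1-h,1-l)$. It gives a space $\tilde Z$ with $J(\tilde Z)=(l'',1-l)$ and $l''<1-h$. By duality, $J(\tilde Z^*)=(l,1-l'')$. Hence
$$J(Z\oplus\tilde Z^*)=(l',h)\cap(l,1-l'')=(l,h).$$
Both $Z$ and $\tilde Z$ are separable and UMD, hence reflexive. So $Z\oplus\tilde Z^*$ is separable, and $U(Z\oplus\tilde Z^*)=(p_0,p_1)$. $\square$
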